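\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Soc}{Soc}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[A CFSG-free generation bound]{A CFSG-free bound for the number of generators of a finite simple group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Two elements suffice to generate any finite simple group
(Steinberg \cite{St}, Aschbacher and Guralnick \cite{AG2}).
The proof goes through the list provided by the Classification of Finite
Simple Groups (CFSG); see the survey \cite{Bu}.
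Many theorems about arbitrary finite groups depend on CFSG through this fact
or through Schreier's Hypothesis.
Pyber \cite{Py} showed that, in the analysis of Babai's graph isomorphism
algorithm, Schreier's Hypothesis can be replaced by an elementary estimate.
Here we find an elementary substitute for two-generation.
As far as we know, nothing essentially better than the trivial bound $\log|T|$
has been proved without CFSG for the number of generators of an arbitrary
finite simple group $T$. We show that fewer than
$$
2\log\log|T|+2
$$
generators are enough, see Theorem~\ref{thm:simple}.

In fact the argument applies to every non-trivial finite group $G$. With high
probability, $O(\log\log|G|)$ random elements generate a subgroup which
contains a non-trivial normal subgroup of $G$ (Theorem~\ref{thm:random}).
This removes CFSG from the theorem of Lubotzky \cite{Lub} and of Detomi and
Lucchini \cite{DL} that a $d$-generator group is generated by
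$d+O(\log\log|G|)$ random elements. It also removes CFSG from the
$n^{O(\log\log n)}$ isomorphism test of Babai, Codenotti, Grochow and Qiao
\cite{BCGQ} for groups without abelian normal subgroups.
In both cases only the implied constant is affected.
Further we obtain, up to a factor $\log\log|G|$, CFSG-free versions of known
results on first cohomology, on maximal subgroups and on generation by
solvable subgroups.

\vskip 5pt
We consider only finite groups, and logarithms are binary. Implied constants
are absolute, and in estimates of the form $O(\log\log|G|)$ we assume
$|G|\ge3$. Our notation is as follows:
\begin{itemize}
\item
  $d(G)$ -- the least number of generators of $G$;
\item
  $\lambda(G)$ -- the number of prime factors of $|G|$, counted with
  multiplicity, so that $\lambda(G)\le\log|G|$;
\item
  $A^x=x^{-1}Ax$, and $\gen{a^H}$ is the subgroup generated by the
  $H$-conjugates of an element $a$;
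\item
  the \emph{core} of a subgroup $A\le G$ is $\bigcap_{x\in G}A^x$, and $A$ is
  \emph{core-free} if its core is trivial;
\item
  $\BE$ -- expectation. Random elements of a group are always independent and
  uniformly distributed.
\end{itemize}

Results depending on CFSG are quoted only for comparison. No proof below uses
them, or the Feit--Thompson theorem.

We start with the analogous question for subsets, which shows what should be
measured. Enlarging a set by a random translate of itself is an old device, in
the spirit of Erd\H os and R\'enyi \cite{ER}.

\begin{prop}\label{prop:sets}
  Let $G$ act transitively on $\Omega$. For a subset $\Delta$ of density
  $\alpha=|\Delta|/|\Omega|$ put $f(\Delta)=\sum_{k\ge1}\alpha^k$.
  If $\Delta\ne\Omega$, then $f(\Delta\cup\Delta^x)\ge2f(\Delta)$ for some
  $x\in G$.
\end{prop}

\begin{proof}
  For random $x$ the complement of $\Delta\cup\Delta^x$ has expected density
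  $(1-\alpha)^2$. So for some $x$ we have
  $f(\Delta\cup\Delta^x)\ge(1-\alpha)^{-2}-1\ge2\alpha/(1-\alpha)$.
\end{proof}

The density cannot keep doubling, but $f$ does, until the whole of $\Omega$ is
reached. Now $\alpha^k$ is the expected density of the intersection of $k$
random translates of $\Delta$. In this form the definition of $f$ can be
carried over to subgroups.

\begin{defn}
  For $A\le G$ and $k\ge1$ let
  $$
  g_k(A)=\BE\log\big|A^{y_1}\cap\dots\cap A^{y_k}\big|,
  $$
  where $y_1,\dots,y_k$ are random elements of $G$. The \emph{weight} of $A$
  in $G$ is
  $$
  \Phi(A)=\sum_{k\ge1}g_k(A)\in[0,\infty].
  $$
\end{defn}

We have $\Phi(A)\ge g_1(A)=\log|A|$, and $A\le B$ implies
$\Phi(A)\le\Phi(B)$. If $A$ is not core-free, then $\Phi(A)=\infty$.

The proof of Proposition~\ref{prop:sets} passes to complements, so it has no
counterpart for subgroups. We use instead the following standard inequalities.
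They may be read as entropy inequalities, as in the work of Chan and Yeung
\cite{CY}.

\begin{lem}\label{lem:index}
  Let $U,V,W$ be subgroups of $G$.
  \begin{enumerate}
  \item If $U\le V$, then $|U:U\cap W|\le|V:V\cap W|$.
  \item $|U:U\cap V\cap W|\le|U:U\cap V|\cdot|U:U\cap W|$.
  \item $|U:U\cap W|\le|U:U\cap V|\cdot|V:V\cap W|$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The index $|U:U\cap W|$ is the number of right cosets of $W$ which meet
  $U$. This gives (1). Next,
  $$
  |U:U\cap W|\le|U:U\cap V\cap W|=|U:U\cap V|\cdot|U\cap V:U\cap V\cap W|.
  $$
  By (1) the last factor is at most $|U:U\cap W|$, and also at most
  $|V:V\cap W|$.
\end{proof}

The closest earlier CFSG-free result known to us is the theorem of Flavell
\cite{Fl} that a group is solvable if all its two-generator subgroups are.
It shows that minimal simple groups are two-generated, which had been deduced
before from Thompson's classification of these groups. In an arbitrary simple
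group we have no information on the structure of the proper subgroups, and our
argument will look only at their orders. Consequently it works for a minimal
normal subgroup of any group.

\begin{thm}\label{thm:key}
  Let $N$ be a minimal normal subgroup of $G$, and let $a\in N$ have order
  $m>1$. Then $N=\gen{a^H}$ for some subgroup $H\le G$ with
  $$
  d(H)<1+\log\frac{\lambda(N)\log|N|}{\log m}.
  $$
  In particular, if $m$ is the largest prime dividing $|N|$, then
  $d(H)<2\log\lambda(N)+1$.
\end{thm}

Two properties of the weight are needed for this. The weight of a core-free
subgroup is small (Lemma~\ref{lem:upper}), and it can always be doubled by
adjoining one conjugate (Lemma~\ref{lem:doubling}).

\begin{lem}[Upper bound for the weight]\label{lem:upper}
  If $A\le G$ is core-free, then
  $\Phi(A)\le\big(\lambda(A)+1\big)\log|A|$.
\end{lem}

\begin{proof}
  Start with $A$ and intersect it with further conjugates, one at a time, so
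  that the intersection decreases at each step. We obtain
  $$
  A^{z_1}\cap\dots\cap A^{z_b}=1\qquad\text{with}\quad b\le\lambda(A)+1.
  $$
  For every $y\in G$ the subgroups $A^{z_iy}$ also intersect trivially.
  So by Lemma~\ref{lem:index}(2) every subgroup $X\le G$ satisfies
  $$
  \log|X|\le\sum_{i=1}^b\log|X:X\cap A^{z_iy}|.
  $$
  If $y$ is random, then each $z_iy$ is uniformly distributed. Therefore
  $$
  \BE\log|X\cap A^y|\le\Big(1-\frac1b\Big)\log|X|.
  $$
  Taking $X=A^{y_1}\cap\dots\cap A^{y_k}$ and averaging, we get
  $g_{k+1}(A)\le(1-\frac1b)g_k(A)$. Hence $\Phi(A)\le b\log|A|$.
\end{proof}

\begin{lem}[Doubling the weight]\label{lem:doubling}
  Let $A\le G$ be core-free.
  \begin{enumerate}
  \item For some $x\in G$ we have $\Phi\big(\gen{A,A^x}\big)\ge2\Phi(A)$.
  \item For at least half of the elements $x\in G$ we have
    $\Phi\big(\gen{A,A^x}\big)\ge\frac32\Phi(A)$.
  \end{enumerate}
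\end{lem}

\begin{proof}
  Let $k\ge1$, and let $Y$ be the intersection of $k-1$ random conjugates of
  $A$ (so $Y=G$ if $k=1$). For a fixed $x\in G$ put
  $$
  \delta_k(x)=\BE\log|A^x\cap Y:A^x\cap A\cap Y|\ge0.
  $$
  The distribution of $Y$ is invariant under conjugation. Conjugating by
  $v^{-1}$ we see that
  \begin{equation}\label{eq:conj}
    \BE\log|A^u\cap Y:A^u\cap A^v\cap Y|=\delta_k(uv^{-1})
  \end{equation}
  for all fixed $u,v\in G$. Set $\delta(x)=\sum_{k\ge1}k\,\delta_k(x)$.

  \begin{enumerate}[\indent a)]
  \item
    Fix $x\in G$ and let $B=\gen{A,A^x}$. We claim that
    \begin{equation}\label{eq:gain}
      g_k(B)\ge g_k(A)+k\,\delta_k(x).
    \end{equation}
    Let $y_1,\dots,y_k$ be random elements. We replace the conjugates of $A$
    by those of $B$ one by one, putting
    $$
    X_i=B^{y_1}\cap\dots\cap B^{y_i}\cap A^{y_{i+1}}\cap\dots\cap A^{y_k}
    \qquad(0\le i\le k).
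    $$
    Then $X_{i-1}=X_i\cap A^{y_i}$, and
    $$
    g_k(B)-g_k(A)=\sum_{i=1}^k\BE\log|X_i:X_i\cap A^{y_i}|.
    $$
    Let $Y_i=\bigcap_{j\ne i}A^{y_j}$. Since $B$ contains both $A$ and $A^x$,
    we have $A^{xy_i}\cap Y_i\le X_i$. So Lemma~\ref{lem:index}(1) gives
    $$
    |X_i:X_i\cap A^{y_i}|\ge
    |A^{xy_i}\cap Y_i:A^{xy_i}\cap A^{y_i}\cap Y_i|.
    $$
    The subgroup $Y_i$ is distributed as $Y$ and is independent of $y_i$.
    By \eqref{eq:conj} the logarithm of the right hand side has expectation
    $\delta_k(x)$, whatever the value of $y_i$. This proves \eqref{eq:gain}.
    Summing over $k$ we obtain
    \begin{equation}\label{eq:sum}
      \Phi\big(\gen{A,A^x}\big)\ge\Phi(A)+\delta(x).
    \end{equation}

  \item
    Now let $x$ be random and independent of $Y$. Then
    $\BE\log|A^x\cap Y|=g_k(A)$. We also have
    $\BE\log|A^x\cap A\cap Y|=g_{k+1}(A)$, as one sees by conjugating
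    $A^{y_1}\cap\dots\cap A^{y_{k+1}}$ by $y_{k+1}^{-1}$.
    The sequence $g_k(A)$ is non-increasing, and tends to $0$ by
    Lemma~\ref{lem:upper}. Hence
    \begin{align*}
      \BE\,\delta(x)&=\sum_{k\ge1}k\big(g_k(A)-g_{k+1}(A)\big)\\
      &=\sum_{j\ge1}\sum_{k\ge j}\big(g_k(A)-g_{k+1}(A)\big)
      =\sum_{j\ge1}g_j(A)=\Phi(A).
    \end{align*}
    So there is an element $z$ with $\delta(z)\ge\Phi(A)$, and the first
    statement follows from \eqref{eq:sum}.

  \item
    For any $x\in G$ apply Lemma~\ref{lem:index}(3) to $U=A^z\cap Y$,
    $V=A^x\cap Y$ and $W=A\cap Y$. By \eqref{eq:conj} we get
    $\delta_k(z)\le\delta_k(zx^{-1})+\delta_k(x)$, and thus
    $$
    \Phi(A)\le\delta(z)\le\delta(zx^{-1})+\delta(x).
    $$
    So the bijection $x\mapsto zx^{-1}$ maps the set of elements with
    $\delta(x)<\frac12\Phi(A)$ into its complement. This set therefore has
    size at most $\frac12|G|$, and the second statement follows from
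    \eqref{eq:sum}.\qedhere
  \end{enumerate}
\end{proof}

\begin{proof}[The proof of Theorem~\ref{thm:key}]
  Let $A_0=\gen a$. As long as $A_i$ is core-free in $G$, use
  Lemma~\ref{lem:doubling}(1) to choose $x_{i+1}\in G$ such that
  $A_{i+1}=\gen{A_i,A_i^{x_{i+1}}}$ has weight at least $2\Phi(A_i)$.
  All the $A_i$ lie in $N$. If $A_i$ is core-free, then it is a proper
  subgroup of $N$, so by Lemma~\ref{lem:upper}
  $$
  2^i\log m\le\Phi(A_i)<\lambda(N)\log|N|.
  $$
  Hence we reach a subgroup $A_s$ which is not core-free, with
  $$
  s<1+\log\frac{\lambda(N)\log|N|}{\log m}.
  $$
  The minimality of $N$ forces $A_s=N$. Put $H=\gen{x_1,\dots,x_s}$.
  Since $H$ normalises $\gen{a^H}$, induction shows that $A_i\le\gen{a^H}$
  for all $i$. Thus $N=\gen{a^H}$.

  If $m$ is the largest prime dividing $|N|$, then
  $\log|N|\le\lambda(N)\log m$, which gives the last statement.
\end{proof}

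For $N=G$ we obtain the result announced at the beginning.

\begin{thm}\label{thm:simple}
  Every finite simple group $T$ satisfies
  $$
  d(T)<2\log\lambda(T)+2\le2\log\log|T|+2.
  $$
  Moreover, every non-identity element of $T$ belongs to a generating set of
  size less than $2\log\log|T|+2$.
\end{thm}

\begin{proof}
  In the notation of Theorem~\ref{thm:key} we have $T=\gen{a,H}$.
  For the first statement take $a$ of the largest possible prime order.
  For the second use $\log m\ge1$ and $\lambda(T)\le\log|T|$.
\end{proof}

Theorem~\ref{thm:key} has two other quick consequences. With CFSG one knows
that $\dim H^1(G,V)<\dim V$ for faithful irreducible modules \cite{AG2}, and
that a group $G$ has $O(|G|^{3/2})$ maximal subgroups \cite{LPS}. The trivial
bound on the number of generators gives only $\log|G|\cdot\dim V$ and
$|G|^{\log|G|}$, respectively.

\begin{thm}\label{thm:cohomology}
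  Let $G\ne1$.
  \begin{enumerate}
  \item If $V$ is a faithful irreducible $G$-module over any field, then
    $$
    \dim H^1(G,V)<\big(2\log\lambda(G)+1\big)\dim V.
    $$
  \item $G$ has at most $|G|^{2\log\lambda(G)+3}$ maximal subgroups.
  \end{enumerate}
\end{thm}

\begin{proof}
  Let $s$ be the largest integer less than $2\log\lambda(G)+1$.

  (1) Let $N$ be a minimal normal subgroup of $G$. As $V$ is faithful and
  irreducible, $N$ fixes no non-zero vector. By Theorem~\ref{thm:key} there
  are $s+1$ elements which generate a subgroup containing $N$. Suppose that a
  cocycle $c\in Z^1(G,V)$ vanishes on these elements. Then it vanishes on
  $N$, so for $u\in N$ and $g\in G$ we have
  $$
  u\cdot c(g)=c(ug)=c(gu^g)=c(g).
  $$
  Hence $c=0$. It follows that $\dim Z^1(G,V)\le(s+1)\dim V$, while the
  coboundaries form a subspace of dimension $\dim V$.

  (2) Let $M$ be a maximal subgroup with core $C$. The group $\bar G=G/C$ is
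  primitive on the cosets of $\bar M=M/C$, so its non-trivial normal subgroups
  are transitive. Hence every non-principal irreducible constituent of the
  permutation character is faithful for $\bar G$. Thus $C$ is the kernel of an
  irreducible character of $G$, which leaves at most $|G|$ choices for $C$.

  Fix $C$. If $\bar G$ has prime order, then $M=C$. Otherwise $\bar M\ne1$,
  and we take a minimal normal subgroup $N$ of $\bar M$. Since $\bar M$ is
  maximal and core-free, it is the normaliser of $N$ in $\bar G$.
  By Theorem~\ref{thm:key}, applied to $\bar M$, the subgroup $N$ is
  determined by a sequence of $s+1$ elements of $\bar G$. So at most
  $|G|^{s+1}$ maximal subgroups have core $C$.
\end{proof}

We turn to random elements, where the second part of
Lemma~\ref{lem:doubling} is used.

\begin{thm}\label{thm:random}
  Let $G\ne1$. The probability that $t$ random elements of $G$ generate a
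  core-free subgroup is at most
  $$
  \frac32\,(\log|G|)^2\Big(\frac56\Big)^t.
  $$
\end{thm}

\begin{proof}
  Put $\Psi(1)=\frac32$, and $\Psi(A)=1/\Phi(A)\le1$ for $1\ne A\le G$.
  Thus $\Psi(A)=0$ if $A$ is not core-free. We claim that for every $A\le G$
  and random $x$
  $$
  \BE\,\Psi\big(\gen{A,x}\big)\le\frac56\,\Psi(A).
  $$
  If $A$ is not core-free, both sides vanish. If $A=1$, then $x\ne1$ with
  probability at least $\frac12$, so the left hand side is at most
  $\frac12\cdot\frac32+\frac12=\frac56\cdot\frac32$.
  In the remaining case $\Psi(\gen{A,x})\le\Psi(A)$ for all $x$, and by
  Lemma~\ref{lem:doubling}(2) we have $\Psi(\gen{A,x})\le\frac23\Psi(A)$ with
  probability at least $\frac12$. This proves the claim.

  Consequently
  $\BE\,\Psi\big(\gen{x_1,\dots,x_t}\big)\le\frac32(\frac56)^t$.
  By Lemma~\ref{lem:upper} every core-free subgroup $A$ has
  $\Psi(A)\ge(\log|G|)^{-2}$. Markov's inequality finishes the proof.
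\end{proof}

To pass to generation of the whole group we sort the maximal subgroups by
their cores, following Lubotzky \cite{Lub}. Theorem~\ref{thm:random} will
replace the CFSG-dependent count of core-free maximal subgroups, due to Pyber,
which is used there. We need the following classical facts
(see \cite[Theorem 4.3B]{DM}), whose proofs are elementary.

\begin{prop}\label{prop:socle}
  A primitive permutation group has at most two minimal normal subgroups.
  If one of them is abelian, then it is regular and it is the only one.
  Otherwise their product has trivial centraliser.
\end{prop}

\begin{defn}
  A maximal subgroup of $G$ with core $C$ is called \emph{affine} if $G/C$ has
  an abelian minimal normal subgroup.
\end{defn}

\begin{lem}\label{lem:nonaffine}
  Let $G\ne1$. The probability that $t$ random elements of $G$ lie in a common
  non-affine maximal subgroup is at most $\frac32(\log|G|)^4\,2^{-t/4}$.
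  In particular, if $G$ has no affine maximal subgroups, then
  $d(G)\le16\log\log|G|+4$.
\end{lem}

\begin{proof}
  Let $C$ be the core of a non-affine maximal subgroup. By
  Proposition~\ref{prop:socle}, $C$ is the intersection of the centralisers of
  at most two chief factors of $G$. By the Jordan--H\"older theorem at most
  $\log|G|$ subgroups occur as centralisers of chief factors. So there are at
  most $(\log|G|)^2$ possibilities for $C$.

  If the $t$ elements lie in a maximal subgroup with core $C$, then their
  images generate a core-free subgroup of $G/C$. Apply
  Theorem~\ref{thm:random} to each $G/C$, and note that
  $(\frac56)^4<\frac12$. The resulting bound is less than $1$ for
  $t=\lceil16\log\log|G|\rceil+3$.
\end{proof}

Part (1) of the next theorem is the result of Lubotzky \cite{Lub} and of
Detomi and Lucchini \cite{DL}, apart from the constants. Part (2) implies that
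$d(G)\le d+O(\log\log|G|)$ when all Sylow subgroups are $d$-generated. Using
CFSG, Guralnick \cite{Gu} and Lucchini \cite{Luc} proved $d(G)\le d+1$.

\begin{thm}\label{thm:expected}
  Let $G\ne1$, and let $e(G)$ be the expected number of random elements that
  have to be drawn until they generate $G$.
  \begin{enumerate}
  \item $e(G)\le d(G)+16\log\log|G|+20$.
  \item If every Sylow subgroup of $G$ can be generated by $d$ elements, then
    $e(G)\le d+16\log\log|G|+21$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Write $\ell=\log|G|$. Put $h=d(G)$ in case (1) and $h=d+1$ in case (2).
  Every irreducible $\BF_pG$-module $V$ satisfies $|Z^1(G,V)|\le|V|^h$.
  In case (1) this holds because a cocycle is determined by its values on
  generators. In case (2) we apply the same remark to a Sylow $p$-subgroup
  $P$, and use that the restriction $H^1(G,V)\to H^1(P,V)$ is injective.

  Let $M$ be an affine maximal subgroup with core $C$. Then
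  $G/C=V\rtimes(M/C)$, where $V$ is an abelian chief factor of $G$ and
  $|G:M|=|V|$. The map sending $g\in G$ to the $V$-component of $gC$ is a
  cocycle, and $M$ is the set of its zeros. So at most $|V|^h$ affine maximal
  subgroups give rise to a module isomorphic to $V$. Up to $G$-isomorphism
  there are at most $\ell$ chief factors. Hence for $t\ge h$ the probability
  that $t$ random elements lie in a common affine maximal subgroup is at most
  $\sum_V|V|^{h-t}\le\ell\,2^{h-t}$.

  Together with Lemma~\ref{lem:nonaffine} this shows that, for $t\ge h$, the
  probability $q_t$ that $t$ random elements fail to generate $G$ satisfies
  $$
  q_t\le3\,\ell^4\,2^{-(t-h)/4}.
  $$
  With $t_0=\lceil h+16\log\ell\rceil$ we obtain
  $$
  e(G)=\sum_{t\ge0}q_t\le t_0+3\sum_{j\ge0}2^{-j/4}<t_0+19,
  $$
  as required.
\end{proof}

Aschbacher and Guralnick \cite{AG1} deduced from CFSG that every group is
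generated by two conjugate solvable subgroups, hence by a solvable subgroup
and one further element. This is a standard tool for reducing enumeration
problems to solvable groups. We can prove the following.

\begin{thm}\label{thm:solvable}
  Every group $G\ne1$ is generated by a solvable subgroup together with at
  most $16\log\log|G|+4$ further elements.
\end{thm}

\begin{proof}
  Fix a chief series $1=G_0<G_1<\dots<G_r=G$. A subgroup $L$ \emph{covers} the
  factor $G_i/G_{i-1}$ if $G_i\le LG_{i-1}$. Let $S$ be minimal among the
  subgroups covering all abelian factors of the series, and let $H$ be minimal
  among those covering all non-abelian factors. Then $\gen{S,H}$ covers every
  factor, so it equals $G$.

  Suppose that $S$ is not solvable. Then for some $i$ the quotient $X/Y$ is
  not solvable, where $X=S\cap G_i$ and $Y=S\cap G_{i-1}$. In particular
  $G_i/G_{i-1}$ is non-abelian. Take a non-normal Sylow subgroup $P/Y$ of
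  $X/Y$. The proper subgroup $N_S(P)$ of $S$ contains $Y$, and $S=N_S(P)X$ by
  the Frattini argument. So $N_S(P)$ covers every factor covered by $S$,
  except possibly $G_i/G_{i-1}$. This contradicts the minimality of $S$.

  By Lemma~\ref{lem:nonaffine} it remains to show that $H$ has no affine
  maximal subgroup. Suppose that $M$ is one, with core $C$ in $H$.
  Let $G_i/G_{i-1}$ be non-abelian, and now put $X=H\cap G_i$ and
  $Y=H\cap G_{i-1}$. These are normal subgroups of $H$, and
  $X/Y\cong G_i/G_{i-1}$ is a direct product of non-abelian simple groups.
  If $Y\not\le M$, then $MY=H$. If $Y\le M$, then $Y\le C$, so $XC/C$ is a
  quotient of $X/Y$ and has no non-trivial abelian normal subgroup. But it is
  normal in $H/C$, whose only minimal normal subgroup is abelian. Hence
  $X\le C$. In both cases $X\le MY$, and so $M$ covers $G_i/G_{i-1}$.
  This contradicts the minimality of $H$.
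\end{proof}

Our last application is to isomorphism testing. The algorithm is that of
Babai, Codenotti, Grochow and Qiao \cite{BCGQ}, whose analysis relies on the
two-generation of simple groups. (Using CFSG, Babai, Codenotti and Qiao
\cite{BCQ} later obtained polynomial time.)

\begin{thm}\label{thm:iso}
  Let $G$ and $H$ be groups of order $n$ without non-trivial abelian normal
  subgroups. There are at most $n^{O(\log\log n)}$ isomorphisms from $G$ to
  $H$. Given the multiplication tables, one can list them all in deterministic
  time $n^{O(\log\log n)}$.
\end{thm}

\begin{proof}
  The socles $\Soc(G)$ and $\Soc(H)$ can be found in polynomial time, since a
  minimal normal subgroup is the normal closure of one element. They are
  direct products of non-abelian simple groups, so they have no affine maximal
  subgroups. By Lemma~\ref{lem:nonaffine}, $\Soc(G)$ has a generating sequence
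  of length $t=O(\log\log n)$. We find one by exhaustive search. Trying its at
  most $n^t$ possible images, we list all isomorphisms
  $\varphi:\Soc(G)\to\Soc(H)$.

  Both socles have trivial centraliser. So conjugation embeds $G$ in
  $\Aut(\Soc(G))$ and $H$ in $\Aut(\Soc(H))$. The map $\varphi$ extends to an
  isomorphism $G\to H$ exactly when it carries the first of these images onto
  the second, and then the extension is unique. This condition can be tested,
  and the extension computed, in polynomial time.
\end{proof}

\begin{rem}
  The term $\log\log|G|$ has the right order of magnitude in
  Theorem~\ref{thm:random}, Lemma~\ref{lem:nonaffine} and
  Theorem~\ref{thm:iso}. Indeed, let $G=\Alt(5)^m$. Any $t$ elements of $G$
  assign one of $60^t$ possible $t$-tuples to each coordinate. If two
  coordinates receive the same tuple, then the generated subgroup contains
  neither of the corresponding direct factors. Hence
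  $d(G)\ge\log m/\log60$. If $60^t\le\sqrt m$ and the elements are random,
  then with probability tending to $1$ as $m\to\infty$ every tuple occurs at
  least twice, and the subgroup is core-free. Finally $|\Aut(G)|\ge m!$.
\end{rem}

\begin{rem}
  We have not obtained an absolute bound for $d(T)$ without CFSG. Such a bound
  cannot come from a sharper form of Theorem~\ref{thm:key}, whose last
  estimate is optimal up to a constant factor. To see this, let $E$ be the
  extraspecial group $2^{1+2r}_+$, acting irreducibly on $N=\BF_3^{\,2^r}$,
  and let $G=N\rtimes E$. An $s$-generator subgroup of $E$ has order at most
  $2^{s+1}$. So $N=\gen{a^H}$ with $a\in N$ implies
  $d(H)\ge r-1=\log\lambda(N)-1$.
\end{rem}

\end{document}
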